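\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{assume}[theorem]{Standing Assumption}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{scheme}[theorem]{Scheme}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\til}{\widetilde}
\newcommand{\ov}{\pitchfork}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Tight chains and convex cocompact embeddings]{Tight chains and convex
cocompact embeddings of cubulated hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20F65, 20F67 (Primary), 57K20, 57M12}
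\keywords{convex cocompact subgroup, mapping class group, cube complex,
tight tree, surface bundle, branched cover}

\begin{abstract}
We show that every hyperbolic group acting geometrically on a CAT(0) cube
complex has a finite index subgroup isomorphic to a convex cocompact subgroup
of the mapping class group of a closed surface. Hence there are convex
cocompact closed hyperbolic $n$-manifold groups for every $n\ge3$, and the
cohomological dimension of convex cocompact groups is unbounded. We adapt the
local criterion behind Mj's tight trees to obtain a surface bundle over the
cube complex that flares uniformly along every line, away from a static
subsurface. The remaining periodic curves are then removed by a tower of
randomly chosen branched covers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec-intro}

A path in the curve complex of a closed surface $S$ is a geodesic as soon as
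the two neighbours of each vertex are far apart in the complement of that
vertex. In \cite{Mj}, Mj used this criterion, whose proof is due to Bromberg,
to define tight trees. He then analysed the surface bundle over a tight tree
one line at a time, showing that all lines flare with the same constants. The
groups arising there are free. We follow this plan with a CAT(0) cube complex
in place of the tree, and apply it to a question not considered in \cite{Mj}:
which groups occur as convex cocompact subgroups of mapping class groups?\\

\noindent{\bf Convex cocompact groups that are not free:}
Following Farb and Mosher \cite{FM}, a subgroup $G$ of the mapping class group
$MCG(S)$ is {\bf convex cocompact} if it has a quasiconvex orbit in
Teichm\"uller space. For finitely generated $G$, each of the following is
equivalent to convex cocompactness:
\begin{enumerate}
\item the associated extension of $\pi_1(S)$ by $G$ is hyperbolic
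\cite{FM,Ham};
\item orbit maps to the curve complex are quasi-isometric embeddings
\cite{KL1,Ham};
\item $G$ is undistorted in $MCG(S)$, and its elements of infinite order are
pseudo-Anosov \cite[Main Theorem]{BBKL}.
\end{enumerate}

As far as we know, all published examples are virtually free. Farb and Mosher
asked whether there are others \cite[Questions 1.7 and 1.9]{FM}. The closest
earlier result is due to Kent and Leininger \cite{KL2}. They found a
type-preserving representation of the figure-eight knot group, and hence purely
pseudo-Anosov surface groups; the convex cocompactness of these is recorded as
open in \cite{DDLRS}. They also ask which hyperbolic $n$-manifold groups have
type-preserving representations into mapping class groups
\cite[Question 4]{KL2}, a question that they trace to Reid. For a closed
manifold, this asks for a purely pseudo-Anosov embedding.

Two results point towards higher dimensions. Leininger and Schleimer \cite{LS}
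embed every $\mathbb H^n$ quasi-isometrically in some curve complex, but not
equivariantly. Bridson \cite{Bri} embeds every virtually special group in some
mapping class group, but with no control over reducible elements.\\

\noindent{\bf Tight chains:}
We attach a twist to each wall of the cube complex, and arrange that the
twisting curves met along any geodesic satisfy an annular version of the
condition in \cite{Mj}. A new feature appears in dimension greater than one.
Walls now have infinite stabilizers, and the stabilizer of a wall preserves its
twisting curve. Thus tightness cannot give convex cocompactness by itself. It
does confine every periodic curve to a region that we can describe, and it does
so uniformly over all the branched covers that we use. This allows us to remove
the periodic curves afterwards.

\subsection{Statement of results}
A group is {\bf cubulated} if it acts properly and cocompactly on a CAT(0) cube
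complex. Our main result is the following (see Section \ref{sec-tower}).

\begin{theorem}\label{main}
Let $G$ be a cubulated hyperbolic group. There exist a finite index subgroup
$G'<G$, a closed orientable surface $S'$ of genus at least two, and an injective
homomorphism $G'\to MCG(S')$ with convex cocompact image. In particular there is
an exact sequence
\[1\to\pi_1(S')\to\Gamma\to G'\to1\]
with $\Gamma$ hyperbolic.
\end{theorem}

Up to finite covers, this answers the question of Kent and Leininger for all
closed hyperbolic $3$-manifolds, and for an infinite family in each higher
dimension.

\begin{cor}\label{cor-mfd}
Let $M$ be a closed hyperbolic $3$-manifold, or a closed arithmetic hyperbolic
$n$-manifold of simplest type. Then the fundamental group of some finite cover
of $M$ is isomorphic to a convex cocompact, and so purely pseudo-Anosov, subgroup
of the mapping class group of a closed surface. Hence convex cocompact groups
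have arbitrarily large cohomological dimension.
\end{cor}

Theorem \ref{main} is a counterpart of the theorem of Douba, Fl\'echelles,
Weisman and Zhu that cubulated hyperbolic groups have Anosov representations
\cite{DFWZ}.\\

\noindent{\bf Steps of the proof and technical issues:}
Let $X$ be the cube complex.
\begin{enumerate}
\item We build a surface bundle $E$ over a finite cover of $G\backslash X$,
with undistorted monodromy, that is tight along every geodesic of $X$.
\item We construct finitely many disjoint sections of $E$. Over any long segment
of $X$, some of them sweep across the part of the fiber that is not being
twisted.
\item We show that every periodic curve, in every suitable branched cover of
$E$, is crossed by many lifts of these sections.
\item A periodic curve cannot be crossed by the branch locus of a double cover.
We therefore take double covers branched along lifts of the sections, until no
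periodic curve is left.
\end{enumerate}

The main difficulty is in (4). Two branch points that travel together create a
new periodic curve. So we may branch along only a small fraction of the lifts,
and must still catch every periodic curve. We choose these lifts at random. For
the union bound to succeed, the crossings that occur during time $R$ must remain
distinct in a finite quotient whose order is only exponential in $R$. Homology
provides such a quotient, because the twists are chosen to act on it through the
Tits representation of a right-angled Coxeter group.

Several other ideas are borrowed. The induction in Proposition \ref{tight} is
that of \cite[Section 2.1]{Mj}, in the form given to it for commuting generators
by Clay, Leininger and Mangahas \cite{CLM}. Moving points along disjoint tracks
is familiar from Crisp and Wiest \cite{CW}. Branching along sections goes back
to Atiyah and Kodaira \cite{At,Ko}. The suggestion that a sufficiently
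complicated multisection might give purely pseudo-Anosov groups is attributed to
Thurston in \cite{KL2}.\\

\noindent{\bf Outline of the paper:}
Section \ref{sec-walls} colours the walls of $X$. Sections \ref{sec-model},
\ref{sec-sections}, \ref{sec-periodic} and \ref{sec-tower} carry out steps (1),
(2), (3) and (4) respectively. Section \ref{sec-ex} gives examples.

\section{Chains of walls in a cube complex}\label{sec-walls}

This section provides a finite colouring of the walls that remembers enough of
the hyperbolicity of $X$ (Proposition \ref{colours}).

Throughout, $G$ is an infinite hyperbolic group acting properly and cocompactly
on a CAT(0) cube complex $X$. We pass to finite index subgroups of $G$ whenever
convenient. Distances and geodesics are taken in the $1$-skeleton, where
triangles are $\delta$-slim for some integer $\delta\ge1$. Distances to a wall
are measured to its carrier, which is convex. Wall stabilizers are quasiconvex.
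A geodesic crosses a wall at most once, and if it does, its distance to the wall
is monotone on either side of the crossing. Two walls are {\bf close} if they
are at most $6\delta$ apart.

\subsection{Separability}
The group $G$ is virtually special \cite{Ag}, so its quasiconvex subgroups are
separable \cite{HW}. Minasyan's theorem \cite{Mi} then gives:

\begin{theorem}\label{sep}
Every product of finitely many quasiconvex subgroups of $G$ is closed in the
profinite topology.
\end{theorem}

In particular $G$ is residually finite, and we assume that it is torsion-free.

\begin{lemma}\label{deep}
Let $K,K'$ be walls, let $d\ge0$, and let $N$ be a finite index normal subgroup
of $G$. Every sufficiently deep finite index normal subgroup $N'$ satisfies the
following.
\begin{enumerate}
\item Distinct walls in one $N'$-orbit are more than $d$ apart.
\item If $K\neq K'$ then $K'\notin N'K$. If $K$ does not cross $K'$, then no
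wall of $N'K$ does.
\item For any wall $H$, if each of $K,K'$ is close to some wall of $N'H$, then
a single wall of $NH$ is close to both.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) and (2), we need $N'$ to avoid finitely many double cosets of wall
stabilizers, none containing $1$. Theorem \ref{sep} allows this.

For (3), let $P,P'$ be the stabilizers of $K,K'$ in $N$. The walls close to $K$
form finitely many orbits $PH_a$, and those close to $K'$ form finitely many
orbits $P'H'_b$. If $H'_b=gH_a$ with $g\in G$ and $PH_a\cap P'H'_b=\emptyset$,
then $1\notin P'g\Stab(H_a)P$. Choose $N'<N$ disjoint from all these sets. If
$N'H$ meets both $PH_a$ and $P'H'_b$, then $N'$ meets $P'g\Stab(H_a)P$. So
$PH_a\cap P'H'_b$ contains a wall, which is as required.
\end{proof}

\subsection{Spines and colours}
Let $B_0$ bound the number of walls within $10\delta$ of a vertex. Put
$r_0=2B_0+1$ and $r=2r_0$.

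\begin{defn}
Cut a geodesic into consecutive blocks of length $r_0$, discarding a shorter
remainder if it is finite. In each block choose an edge whose wall is more than
$10\delta$ from both ends of the block. The chosen edges form a {\bf spine}.
\end{defn}

Spines exist by the choice of $r_0$, and consecutive spine edges are less than
$r$ apart. From now on every geodesic comes with a spine.

\begin{lemma}\label{gate}
Let $K,K'$ be the walls of consecutive spine edges, and let $z$ be the common
end of their blocks. Any wall $H$ close to both $K$ and $K'$ is within $3\delta$
of $z$.
\end{lemma}

\begin{proof}
Form a geodesic hexagon with one side along the given geodesic through $z$,
three sides in the carriers of $K,H,K'$, and two connecting sides of length at
most $6\delta$. The point $z$ is within $3\delta$ of one of the five other
sides. All of these except the side in $H$ are more than $4\delta$ from $z$.
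\end{proof}

There are finitely many $G$-orbits of such pairs $(K,K')$. Choose finite index
normal subgroups $N_0>N_1>N_2$ as follows. The group $N_0$ satisfies Lemma
\ref{deep}(1) with $d=6(r_0+\delta)$. For $i=0,1$, Lemma \ref{deep}(3) holds
with $(N,N')=(N_i,N_{i+1})$ for all these pairs.

Let $V$ be the finite set of $N_2$-orbits of walls. We call its elements
{\bf colours}, and colour each edge by its wall. Two colours {\bf cross} if they
contain walls that cross. Two colours $u,w$ {\bf overlap}, written $u\ov w$, if
no wall of $N_1u$ is close to a wall of $w$. Both relations are symmetric and
irreflexive, and colours that cross do not overlap.

\begin{prop}\label{colours} Along any geodesic:
\begin{enumerate}
\item[(C1)] Consecutive spine edges have overlapping colours.
\item[(C2)] Between two edges of the same colour $u$ lies a spine edge whose
colour overlaps $u$.
\item[(C3)] If each of $w,w'\in V$ crosses the colours of the same two
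consecutive spine edges, then $w$ and $w'$ do not overlap.
\end{enumerate}
\end{prop}

\begin{proof}
Let $K,K',z$ be as in Lemma \ref{gate}. If (C1) fails, then each of $K,K'$ is
close to a wall of $N_1K$. So some wall of $N_0K$ is within $3\delta$ of $z$. By
the choice of $N_0$ this wall is $K$, which contradicts $d(K,z)>10\delta$.

Suppose that (C2) fails for edges with walls $H\ne H'$. These edges are more
than $6r_0$ apart, so at least two spine edges lie between them. For each
consecutive pair of these, we find as above a wall of $N_0H$ within $3\delta$ of
the corresponding point $z$. List these walls in order, with $H$ first and $H'$
last. Successive walls of the list are within $6(r_0+\delta)$, so they are equal.
Thus $H=H'$, a contradiction.

In (C3), each of $N_1w$ and $N_1w'$ contains a wall within $3\delta$ of $z$, and
these two walls are close.
\end{proof}

\section{Geometry of the model bundle}\label{sec-model}

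We now build the bundle $E$, and prove two estimates that hold uniformly along
all geodesics of $X$: exponential growth in homology (Lemma \ref{tits}) and
flaring (Proposition \ref{flare}).

\subsection{Building blocks}
Let $B$ be the symmetric bilinear form on $\Z^V$ with $B(e_u,e_u)=1$, with
$B(e_u,e_w)=-2$ if $u\ov w$, and with $B(e_u,e_w)=0$ otherwise. Plumb oriented
annuli with cores $a_u,b_u$ $(u\in V)$ so that $a_u$ meets $b_w$ in
$|B(e_u,e_w)|$ points, with algebraic intersection number
$\langle a_u,b_w\rangle=B(e_u,e_w)$, and so that there are no other
intersections. Glue one connected surface of genus $2$ along the whole boundary,
to obtain a closed oriented surface $S$.

The annuli about $a_u$ and $b_u$ form a one-holed torus $S_u$. For $u\neq w$,
the tori $S_u,S_w$ meet only if $u\ov w$, and they then meet in four squares.
These squares are the {\bf junctions}; they are pairwise disjoint. In the
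universal cover $\til S$, two lifts of the curves $\partial S_u$ cross at most
once, and no three cross pairwise. So we may fix a hyperbolic metric on $S$ in
which every $\partial S_u$ is geodesic.

Let $\nu$ be a large integer, to be fixed in Proposition \ref{flare}. Let $f_u$
be a diffeomorphism supported in the interior of $S_u$ that represents
$(T_{a_u}T_{b_u})^{3(2\nu+1)}$, where $T$ denotes a Dehn twist. Then $f_u^2$
represents $T_{\partial S_u}^{2\nu+1}$. On homology, $f_u$ acts by $-1$ on
$H_1(S_u)$ and trivially on its orthogonal complement. Hence
\begin{equation}\label{eq-refl}
f_u^{\pm1}(a_w)=a_w-2B(e_u,e_w)a_u,\qquad
f_u^{\pm1}(b_w)=b_w-2B(e_u,e_w)b_u .
\end{equation}
The representatives $f_u$ will be adjusted once, in Lemma \ref{generic}. The
choice of $\nu$ does not depend on them.

Fix a base vertex $\ast$ of $X$. For a vertex $x$, let
$\sigma(x)\in(\Z/2)^V$ count the walls of each colour separating $x$ from
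$\ast$. Define diffeomorphisms $\Phi_x$ of $S$ by $\Phi_\ast=\mathrm{id}$ and
$\Phi_{x'}=f_u\Phi_x$ whenever $xx'$ is an edge of colour $u$ with
$\sigma_u(x)=0$. This is consistent around squares, since crossing colours have
disjoint tori.

Replace $G$ by $\{g\in N_2:\sigma(g\ast)=0\}$. Then
$\Phi_{gx}=\Phi_x\Phi_{g\ast}$, so $G$ acts on $S$ by
$gz=\Phi_{g\ast}^{-1}(z)$.

\begin{defn}
The {\bf model bundle} is $E=G\backslash(X\times S)\to G\backslash X$. For a
vertex $x$, the metric $d_x$ on $S$ or $\til S$ is the pull-back of the
hyperbolic metric by $\Phi_x$.
\end{defn}

Let $W$ be the free product of $|V|$ copies of $\Z/2$. It acts on
$\Omega=(\Z/2)^V\times S$ by
\[u\cdot(\sigma,z)=(\sigma+e_u,f_u^{\pm1}z),\]
where the sign is $+$ exactly when $\sigma_u=0$. The {\bf chart} of $z\in S$ at
$x$ is $(\sigma(x),\Phi_xz)\in\Omega$. Crossing an edge of colour $u$ changes the
chart by $u$. The chart of $gz$ at $gx$ equals the chart of $z$ at $x$.\\

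\noindent{\bf Notation along a geodesic:}
Let $(x_t)$ be a geodesic in $X$. Edge $j$ joins $x_j$ to $x_{j+1}$ and has
colour $u_j$. We write $i\ov j$ for $u_i\ov u_j$, and $\Phi_t,d_t$ for
$\Phi_{x_t},d_{x_t}$. Let $Y_j,\alpha_j,a_j,b_j$ be the images of
$S_{u_j},\partial S_{u_j},a_{u_j},b_{u_j}$ under $\Phi_j^{-1}$.

For $y,z\in\til S$, let $\iota_j(y,z)$ be the number of lifts of $\alpha_j$ that
meet the $d_j$-geodesic $[y,z]$. The function $\iota_j$ satisfies the triangle
inequality, and its balls are $d_j$-convex. Fix $c_0$ such that $\iota_j\le c_0$
whenever $d_j\le1$.

\subsection{Growth in homology}
Fix an edge $k$. By \eqref{eq-refl}, for $t\le k$ we have
$\Phi_ta_k=\sum_uv_t(u)a_u$ and $\Phi_tb_k=\sum_uv_t(u)b_u$ in homology. Here
$v_k=e_{u_k}$, and $v_j$ is the $B$-reflection of $v_{j+1}$ in $e_{u_j}$. Put
\[m_j=B(e_{u_j},v_j)=\langle a_j,b_k\rangle=\langle a_k,b_j\rangle,
\qquad n_t=\|v_t\|_1 .\]
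Then $m_k=1$ and $v_j=v_{j+1}+2m_je_{u_j}$. Also
$\langle a_j,a_k\rangle=\langle b_j,b_k\rangle=0$. The numbers $m_j,n_t$ depend
on $k$, but all constants below are independent of $k$ and of the geodesic.

\begin{lemma}\label{tits}
Let $i<j\le k$.
\begin{enumerate}
\item $m_i\ge0$. If $i\ov j$ then $m_i\ge2m_j$. If $u_i=u_j$ then $m_i\ge4m_j$.
\item $m_i\le2n_{i+1}$ and $1\le n_{i+1}\le n_i\le5n_{i+1}$.
\item Suppose that $k$ is a spine edge. Then $n_t\le Cm_t$ for all spine edges
$t\le k$, and $n_{t'}\le C2^{-(t'-t)/r}n_t$ for all $t\le t'\le k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) by downward induction on $i$. If the colour $u_i$ does not recur in
$(i,k]$, then $m_i$ is the sum of $4m_l$ over $i<l<k$ with $l\ov i$, plus $2$ if
$k\ov i$. The claims follow. Otherwise let $i'$ be its next occurrence. Then
\[m_i=-m_{i'}+4\sum_{i<l<i',\ l\ov i}m_l .\]
The sum is nonempty by (C2), and each term satisfies $m_l\ge2m_{i'}$. Thus
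$m_i\ge2m_l\ge4m_{i'}$ for each such $l$. The claims for $j>i'$ follow from
those for $i'$. Item (2) follows from (1) and $|B(e_u,e_w)|\le2$.

For (3), let $t$ be a spine edge. Call $j\in(t,k)$ regular if it overlaps a
spine edge in $[t,j)$, and assign to it the last such edge $l$, so that
$m_j\le m_l/2$. By (C2), the edges assigned to the same $l$ have distinct
colours, and so do the irregular edges. By (C1) and (1), the numbers $m_l$ at
least halve at each step along the spine. So the regular edges have
$\sum m_j\le|V|m_t$. Each of the at most $|V|$ irregular edges multiplies the
norm by at most $5$. Hence $n_t\le5^{|V|}(3+2|V|)m_t$. The decay estimate
follows from this, (2), and the halving along the spine.
\end{proof}

\begin{cor}\label{undistorted}
There is $c>0$ such that each $g\in G$ acts on $H_1(S;\R)$ with norm at least
$c\,2^{d(\ast,g\ast)/r}$.
\end{cor}

\begin{proof}
Let $i,k$ be the first and last spine edges of a geodesic from $\ast$ to
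$g\ast$. Then $a_i$ and $g^{-1}b_k$ have bounded norm, while
$\langle a_i,b_k\rangle\ge2^{(k-i)/r}$.
\end{proof}

\begin{lemma}\label{fill}
If $j\ov k$, then with geodesic representatives $\alpha_k$ cuts $Y_j$ into
discs. In particular $\alpha_j$ and $\alpha_k$ intersect essentially.
\end{lemma}

\begin{proof}
Every essential nonperipheral simple curve in $Y_j$ is nonseparating, while
$\alpha_k$ separates $S$. So if either claim fails, some nonseparating curve
$\eta\subset Y_j$ misses $\alpha_k$. In the given bases, the orthogonal
projections between $H_1(Y_j)$ and $H_1(Y_k)$ are both multiplication by
$m=\langle a_j,b_k\rangle$, and $m\ge2$ by Lemma \ref{tits}. If $\eta$ lies
outside $Y_k$, then $m[\eta]=0$. If it lies inside, then $m^2[\eta]=[\eta]$.
Both are impossible.
\end{proof}

A {\bf $D$-thread} is a sequence $y=(y_t)$ in $\til S$ with
$d_t(y_t,y_{t+1})\le D$. Points are regarded as constant threads. Let $\omega_u$
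be a closed $\R^2$-valued $1$-form supported in $S_u$, with periods
$(\langle\cdot,a_u\rangle,\langle\cdot,b_u\rangle)$. For a spine edge $k$ and
threads $y,z$, define the {\bf height}
\[h_k(y,z)=\int_{y_k}^{z_k}\Phi_k^*\omega_{u_k}\in\R^2 .\]
Heights are additive, and $h_k(y,\gamma y)=0$ if $\gamma\in\pi_1(S)$ is
null-homologous.

\begin{lemma}\label{height}
Let $y,z$ be $D$-threads and let $k$ be a spine edge.
\begin{enumerate}
\item If $t\le k$ and $d_t(y_t,z_t)\le D$, then $|h_k(y,z)|\le C(D)\,n_t$.
\item If $k'$ is the preceding spine edge, then
\[|h_k(y,z)|\le C\big(\iota_k(y_k,z_k)+\iota_{k'}(y_k,z_k)+1\big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
The forms $\omega^t=\Phi_t^*\sum_uv_t(u)\omega_u$ are cohomologous, and
$\omega^t$ has $d_t$-norm at most $Cn_t$. So $\omega^t-\omega^{t+1}$ has a
primitive on $S$ bounded by $Cn_t$. Hence $\int_{y_t}^{z_t}\omega^t$ changes by
at most $C(D)n_t$ when $t$ increases by one. Summing with Lemma \ref{tits}(3)
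gives (1).

The geodesic $[y_k,z_k]$ passes through lifts of $Y_k$ at most $\iota_k+1$
times. By Lemma \ref{fill}, a passage of length $l$ meets at least $l/C-1$
geodesic lifts of $\alpha_{k'}$. The constant is uniform since $k-k'<r$. This
gives (2).
\end{proof}

\subsection{Tightness and flaring}
Let $d_\alpha$ denote distance in the annular curve complex of $\alpha$
\cite[Section 2.4]{MM}. We use the Behrstock inequality
\cite[Theorem 4.3]{Be}: there is $K$ such that
$\min\{d_\alpha(\alpha',\mu),d_{\alpha'}(\alpha,\mu)\}\le K$ for all
intersecting curves $\alpha,\alpha'$ and all complete markings $\mu$. The next
statement says that the curves $\alpha_j$ form a {\bf tight chain}.

\begin{prop}\label{tight}
There is $K$, independent of $\nu$, such that if $\nu>6K$, $i<j<k$ and
$i\ov j\ov k$, then $d_{\alpha_j}(\alpha_i,\alpha_k)\ge\nu-9K$.
\end{prop}

\begin{proof}
Fix a complete marking $\mu$, and put $\mu_t=\Phi_t^{-1}\mu$. Enlarge $K$ so
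that for every $u$:
\begin{enumerate}
\item[(a)] $d_\alpha(\mu,\partial S_u)\le K$ for every $\alpha$ that intersects
$\partial S_u$;
\item[(b)] $d_{\partial S_u}(\mu,f\mu)\le K$ for every $f$ supported off $S_u$;
\item[(c)] $d_{\partial S_u}(\mu,f_u^{\pm1}\mu)\ge\nu-K$.
\end{enumerate}
We claim that $d_{\alpha_j}(\mu_{j+1},\mu_t)\le3K$ for all $t>j$, and induct on
$t-j$. Let $l$ be the first edge in $(j,t)$ with $l\ov j$, or $l=t$ if there is
none. By (C2), the edges in $(j,l)$ have tori disjoint from $S_{u_j}$. So
$d_{\alpha_j}(\mu_{j+1},\mu_l)\le K$ and $\Phi_l\alpha_j=\partial S_{u_j}$.

If $l<t$, then (a), (c) and the inductive hypothesis for $l$ give
$d_{\alpha_l}(\alpha_j,\mu_t)\ge\nu-5K>K$. Hence
$d_{\alpha_j}(\alpha_l,\mu_t)\le K$. Since $d_{\alpha_j}(\mu_l,\alpha_l)\le K$,
the claim follows.

By Lemma \ref{fill} and (a), we get $d_{\alpha_j}(\mu_{j+1},\alpha_k)\le4K$.
Symmetrically $d_{\alpha_j}(\mu_j,\alpha_i)\le4K$. Now apply (c).
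\end{proof}

This yields a flaring inequality, in the spirit of \cite{BF}, for the trees dual
to the curves $\alpha_j$.

\begin{prop}\label{flare}
For $\nu$ large the following holds. If $i<j<k$ and $i\ov j\ov k$, then for all
$y,z\in\til S$,
\[\iota_i(y,z)+\iota_k(y,z)\ge4\iota_j(y,z)-C,\]
where $C$ depends only on $k-i$. Hence geometric intersection numbers with any
closed curve $\gamma$ satisfy
$i(\gamma,\alpha_i)+i(\gamma,\alpha_k)\ge4\,i(\gamma,\alpha_j)$.
\end{prop}

\begin{proof}
Replace $\alpha_i,\alpha_k$ by $d_j$-geodesics. This changes $\iota_i,\iota_k$
by an amount bounded in terms of $k-i$. Let $A',A,A''$ be consecutive lifts of
$\alpha_j$ meeting $[y,z]$. Identify each arc of
$\partial\til S\setminus\partial A$ with $\R$, so that a generator of $\Stab(A)$
acts by $+1$. The line $A'$ is disjoint from its translates, so its ends lie
within $1$ of a point $\xi$ of one arc. Likewise the ends of $A''$ lie within
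$1$ of a point $\zeta$ of the other.

Choose lifts of $\alpha_i$ and $\alpha_k$ crossing $A$, with ends
$(\xi_i,\zeta_i)$ and $(\xi_k,\zeta_k)$. The $n$th translate of the first
separates $A'$ from $A''$ whenever $\xi_i+n-\xi$ and $\zeta_i+n-\zeta$ have
opposite signs and absolute values greater than $1$. This happens for at least
$|(\xi_i-\zeta_i)-(\xi-\zeta)|-3$ values of $n$, and similarly for $k$.

Now $|(\xi_i-\zeta_i)-(\xi_k-\zeta_k)|$ differs from
$d_{\alpha_j}(\alpha_i,\alpha_k)$ by at most a universal constant. By
Proposition \ref{tight}, for $\nu$ large at least $8$ lifts of $\alpha_i$ or
$\alpha_k$ separate $A'$ from $A''$. Along $[y,z]$ there are at least
$(\iota_j-2)/2$ such triples with disjoint interiors, which gives the first
inequality. Apply it to $(y,\gamma^ny)$ and let $n\to\infty$ to get the second.
\end{proof}

We fix such a $\nu\ge3$ for the rest of the paper.

\section{Sections of the model bundle}\label{sec-sections}

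In this section we construct finitely many disjoint sections of $E$ that sweep
across the untwisted part of the fiber (Proposition \ref{sweep}). Each section
is constant in $X\times S$ except across certain walls, where it runs along an
arc that we call a wire. To keep the sections disjoint, wires used at crossing
walls must be disjoint.

\subsection{Cuts}
A set $\Theta\subset V$ is {\bf admissible} if
\begin{enumerate}
\item[(A1)] $|\Theta|\ge2$, and the relation $\ov$ makes $\Theta$ a connected
graph;
\item[(A2)] for all $w\ov w'$ in $V$, some $u\in\Theta$ does not cross both $w$
and $w'$.
\end{enumerate}
Put $S_\Theta=\bigcup_{u\in\Theta}S_u$. A complete geodesic in $\til S$ is
{\bf static} for $\Theta$ if it misses the preimage of $S_\Theta$. By (A1), each
$\partial S_u$ with $u\in\Theta$ is crossed by another. So static geodesics stay
a definite distance from the preimage of $S_\Theta$.

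A {\bf cut} for $\Theta$ is an immersed path $\eta^-\eta^0\eta^+$ in $S$ that
misses all junctions, is transverse to all $\partial S_u$, and satisfies the
following.
\begin{enumerate}
\item The path $\eta^0$ meets $S_\Theta$ exactly in its endpoints.
\item Each $\eta^\pm$ is an essential proper arc of a torus $S_{w^\pm}$, with
$w^\pm\in\Theta$.
\item The endpoints of a lift of $\eta^0$ are separated by a static geodesic.
\end{enumerate}

A static geodesic lies in a convex polygon complementary to the preimage of
$S_\Theta$. Within a bounded distance of any of its points, this polygon has a
side on each side of the geodesic. There are finitely many such pairs of sides
up to $\pi_1(S)$. Since the junctions are disjoint discs, each pair is joined by
the middle part of a cut. So for each admissible $\Theta$ we fix a finite list
of cuts such that \emph{every static geodesic separates the endpoints of a lift
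of $\eta^0$, for some cut in the list}.

Label each passage of a cut through a torus $S_w$, $w\in V$, by an element
$\theta\in\Z/2$. We take all labellings, and treat them as separate paths.
Points of paths are distinguished by their parameters. For a point $z$ of a
passage through $S_w$ with label $\theta$, define its {\bf front} and
{\bf trace} in $\Omega$ by
\[\Fr(z)=\{(\sigma,z):\sigma_w=\theta\},\qquad \Tr(z)=\Fr(z)\cup w\cdot\Fr(z).\]
The set $w\cdot\Fr(z)$ lies over a single point $z^*=f_w^{\pm1}z$. For $z$
outside the tori, put $z^*=z$ and $\Fr(z)=\Tr(z)=(\Z/2)^V\times\{z\}$. The point
$z$ is {\bf free} if $z^*$ lies in no junction. The trace of a free point is
$W$-invariant.

\begin{lemma}\label{generic}
After a small perturbation of the paths and an isotopy of the maps $f_w$, the
points that are not free form finitely many subarcs, called {\bf corridors},
with the following properties.
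\begin{enumerate}
\item A corridor in $S_w$ is mapped by $z\mapsto z^*$ to an embedded arc in a
junction of $S_w\cap S_{w'}$, for some $w'$. This arc joins the two sides lying
on $\partial S_{w'}$, and is transverse to them. We say that the corridor has
type $(w,w')$.
\item Corridors of the same type give disjoint arcs.
\item The images under $f_w$ and $f_w^{-1}$ of the arc of a corridor in $S_w$
miss all junctions.
\end{enumerate}
\end{lemma}

\begin{proof}
Each junction in $S_w$ is a band about a proper arc of $S_w$. Let $A$ be the
union of these arcs, and choose slightly wider disjoint bands that miss the
paths. Perturb the paths so that the arcs traced by $z^*$ meet $A$
transversally, at distinct points. Let $y=f_w^{e}(z)$ be such a point, where
$e=\pm1$. Then $f_w^{-e}(y)=z\notin A$. A small change of $f_w^e$ near $y$ gives
$f_w^e(y)\notin A$ as well. Now conjugate $f_w$ by a diffeomorphism of $S_w$,
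supported in the wider bands, that squeezes each junction into a sufficiently
thin neighbourhood of its arc.
\end{proof}

Since $f_w$ twists at least $\nu$ times about $\partial S_w$, each $\eta^\pm$
contains a corridor of type $(w^\pm,w')$ for every $w'\ov w^\pm$. Truncate
$\eta^-$ and $\eta^+$, each just beyond one of its corridors as seen from
$\eta^0$. We call these two corridors the {\bf exits}. Again we take all
possible truncations, and treat them as separate paths. We perturb them so that
Lemma \ref{generic} still holds.

Two distinct points of these paths are {\bf mates} if they are free with the
same trace, or if they lie in corridors and have the same $z^*$. In the second
case the corridors have types $(w,w')$ and $(w',w)$. By general position we may
assume that there are finitely many mates, that no point has two mates, and that
no endpoint of a path or corridor has a mate.

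Call $z$ {\bf tame} if it is free, or if $z^*$ is interior to a junction of
$S_w\cap S_{w'}$ and the four points $f_w^{\pm1}z^*,f_{w'}^{\pm1}z^*$ lie in no
junction. Tameness is an open condition. Points with mates are tame, by Lemma
\ref{generic}(3).

\begin{lemma}\label{tame}
If $z$ is tame, all points of $\Omega$ near $\Tr(z)$ have $W$-orbits of size at
most $5\cdot2^{|V|}$. If $z\ne z'$ are not mates, then
$\Tr(z)\cap\Tr(z')=\emptyset$. If moreover $z$ is tame, then
$W\cdot\Tr(z)\cap W\cdot\Tr(z')=\emptyset$.
\end{lemma}

\begin{proof}
A trace is determined by any one of its points that lies outside the junctions.
It contains a point over a junction only when that point lies over $z^*$. This
gives the second claim, and the other two when $z$ is free.

Let $z$ be tame and not free. A point of $\Omega$ over $z^*$ is moved in $S$
only by $w$ and $w'$. If one of these moves it, the image is moved only by that
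same generator, which returns it to $z^*$. So the orbit lies over five points of
$S$, and the same holds nearby. Moreover, a trace that meets $W\cdot\Tr(z)$
contains a point over $z^*$. It is therefore the trace of $z$ or of its mate.
\end{proof}

\subsection{Wires}
Let $W_u<W$ be generated by $u$ and the colours that cross $u$. The charts of a
point along the carrier of a wall of colour $u$ lie in a single $W_u$-orbit.

A {\bf wire} is a closed subarc $e$ of one of the paths for $\Theta$, together
with a colour $u\in\Theta$. Let $U(e)\subset\Omega$ be the union of the fronts
of its points in $\eta^0$ and the traces of its points in $\eta^\pm$. Its
{\bf range} is $W_u\cdot U(e)$.

\begin{prop}\label{wires}
The paths can be subdivided into wires so that:
\begin{enumerate}
\item Endpoints of wires are tame. The first and last wires of a path have
colours $w^-,w^+$ and free endpoints. Each contains one exit and meets no other
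corridor.
\item For a wire $e$ of colour $u$, all points near $U(e)$ have $W_u$-orbits of
size at most $5\cdot2^{|V|}$. In particular, ranges are finite unions of arcs.
\item Wires whose colours cross have disjoint ranges.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf Step 1: Exits.} Enlarge each exit slightly to a wire. If its type is
$(w,w')$, give it the colour $w$. Since $w'$ is not a generator of $W_w$, the
traces of its points are $W_w$-invariant.\smallskip

\noindent{\bf Step 2: Mates.} Let $z,z'$ be mates, on paths for
$\Theta,\Theta'$. About each of them that is not in an exit, take a short wire
of tame points. We colour these wires so that (3) holds for the two wires
containing $z,z'$.

If both points lie in exits, their colours overlap, and there is nothing to do.
If neither does, apply (A2) for $\Theta$ to an overlapping pair in $\Theta'$.
This gives colours $u\in\Theta$ and $u'\in\Theta'$ that do not cross.

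Suppose that only $z$ lies in an exit, of type $(w,w')$. If $w'\in\Theta'$, give
the wire about $z'$ the colour $w'$. Otherwise $z'$ lies in the middle part of
its path. Give its wire a colour $u'\in\Theta'$ that does not cross both $w$ and
$w'$. If $u'$ crosses $w$, then $w'$ is not a generator of $W_{u'}$. The range
then lies over the wire itself, which misses $S_w$, whereas the range of the
exit wire lies over $S_w$.\smallskip

\noindent{\bf Step 3: Other corridors.} Make each remaining piece of a corridor
into a wire, enlarging it slightly past any end of the corridor. Let $(w,w')$ be
its type. If $w\in\Theta$, give it the colour $u=w$. Otherwise give it a colour
$u\in\Theta$ that does not cross both $w$ and $w'$.

If $w'$ is not a generator of $W_u$, the traces along the wire are
$W_u$-invariant. If it is, then $w\notin\Theta$ and $w$ is not a generator of
$W_u$, so the fronts are $W_u$-invariant. In either case the range lies in the
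union of the traces.\smallskip

\noindent{\bf Step 4: The rest.} What remains consists of free points, and we
colour its components arbitrarily. Condition (1) now holds. Condition (2) holds
by Lemma \ref{tame} for wires of tame points. For the other wires it holds
because the invariance in Steps 1 and 3 persists at nearby points.

By Lemma \ref{tame} and Step 2, condition (3) can fail only for consecutive
wires of one path. At least one of two consecutive wires consists of tame points.
Split off from it, next to the common endpoint, several short wires containing no
mates. By (A1) we can colour these so that consecutive colours are equal or
overlap. Such colours do not cross.
\end{proof}

Let $Q$ bound the number of wires in a path.

\subsection{Windows and their sections}\label{sec-windows}
Let $I$ be a large integer, to be fixed in Standing Assumption \ref{standing}.
Constants denoted by $C$ will not depend on $I$. The {\bf symbol} of edge $j$ is
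the pair $(u_j,\sigma(x_j))$.

\begin{defn}
A {\bf window} is a segment $T=[a,b]$ of a bi-infinite geodesic, together with
its spine edges, an integer $p\ge r$, and two spine edges $t^-<t^+$, such that:
\begin{enumerate}
\item every symbol occurring in $T$ occurs among any $p$ consecutive edges of
$T$;
\item $t^--a\ge3p$, $\ b-t^+\ge3p$, and $t^+-t^-\ge(8Q+4)p+2I$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{windows}
There is $R_0$ such that every segment of length $R_0$ of a bi-infinite geodesic
contains a window. In a window, each edge $j\in[t^-,t^+]$ overlaps a spine edge
within distance $p$ on either side. The set $\Theta$ of colours in a window is
admissible.
\end{lemma}

\begin{proof}
Put $p_0=r$ and $p_i=(8Q+12)p_{i-1}+2I$. A segment of length $p_i$ with at most
$i$ symbols is either a window with $p=p_{i-1}$, or contains a segment of length
$p_{i-1}$ with at most $i-1$ symbols. This proves the first claim by induction.
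The second follows from (C2). Together with (C1) it gives (A1), and (C3) gives
(A2).
\end{proof}

We consider only windows of length at most $R_0$. These form finitely many
$G$-orbits.

Fix a window $T$ with colour set $\Theta$. The subsurface
$\Phi_t^{-1}(S_\Theta)$, and the metric $d_t$ outside it, do not depend on
$t\in T$. We transfer static geodesics by $\Phi_t^{-1}$, and call them the
{\bf static lines} of $T$.\\

\noindent{\bf Choice of a path:}
Take a cut from the list for $\Theta$. For $w\notin\Theta$, the coordinate
$\sigma_w$ is constant on $T$. Use its value to label the passages of $\eta^0$
through $S_w$.

Call a corridor of $\eta^\pm$, of type $(w,w')$ and with label $\theta$,
{\bf active} if $T$ contains an edge of colour $w'$ on which $\sigma_w\ne\theta$.
By (A1), each of $\eta^\pm$ can be labelled so that it has an active corridor.
Take the first active corridors, as seen from $\eta^0$, as the exits.

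Let the resulting path have $l$ wires. Choose edges $j_1<\dots<j_l$ having the
colours of these wires, at least $6p$ apart, and at least $I+2p$ inside
$[t^-,t^+]$. Their walls $K_1,\dots,K_l$ are pairwise disjoint. Indeed, if two
of them crossed, the midpoint of the segment between their edges would be within
$\delta$ of one of them. By monotonicity of distance, so would another wall of
the same colour. This contradicts the choice of $N_0$.

Let $e_i\subset S$ be the arc whose chart at $x_{j_i}$ is the part of $U$ of the
$i$th wire lying over $\sigma(x_{j_i})$. No corridor of $\eta^\pm$ other than an
exit is active. So for $1<i<l$ we would get the same arc from any other vertex of
$T$, and the same holds for the free endpoints of $e_1$ and $e_l$. Hence the
$e_i$ form a path, with $e_i$ running from a point $z_{i-1}$ to a point $z_i$.\\

\noindent{\bf The section:}
Use Lemma \ref{tame}, Proposition \ref{wires}(2), Theorem \ref{sep} and Lemma
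\ref{deep}(2) to choose a finite index subgroup $G_1<G$ such that:
\begin{enumerate}
\item $G_1$ fixes a neighbourhood of each $z_i$ pointwise;
\item $G_1\cap\Stab(K_i)$ fixes a neighbourhood of $e_i$ pointwise;
\item the walls crossed by $T$ lie in distinct $G_1$-orbits, and no two walls of
$\bigcup_iG_1K_i$ cross.
\end{enumerate}

Give each vertex of $X$ a position in $\{0,\dots,l\}$. The first vertex of $T$
has position $0$. Crossing a wall of $G_1K_i$ applies the transposition
$(i-1\ \ i)$, and crossing any other wall does nothing. This is well defined by
(3), and is invariant under a finite index subgroup of $G_1$.

Define $s:X\to S$ to be $z_i$ on each cube whose vertices all have position $i$.
On any other cube the position changes between $i-1$ and $i$ across a single
wall $gK_i$, with $g\in G_1$. There we let $s$ run along $ge_i$, as a function
of the coordinate transverse to that wall. By (1) and (2), $s$ is well defined,
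continuous, and equivariant for a finite index subgroup. Along $T$ it traverses
$e_1\cdots e_l$.

Doing this for each cut in the list gives the {\bf crew} of $T$. Construct crews
for representatives of the $G$-orbits of windows, and translate them. Then
replace $G$ by a finite index normal subgroup for which all these maps are
equivariant. The orbits of windows under this group are the {\bf types},
numbered $\kappa=1,\dots,\kappa_0$. Types will not be refined when we pass to
further subgroups. Each type has a crew of sections of $E$, and sections in
different crews are regarded as different. We also fix one constant
{\bf spare section}, at a point outside all tori and paths.

\begin{lemma}\label{disjoint}
After an arbitrarily small perturbation of the points $z_i$ and the arcs $e_i$,
these sections are pairwise disjoint. Their speeds along edges are bounded by a
constant $D_0$ independent of $I$.
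\end{lemma}

\begin{proof}
By (1) and (2), small perturbations still define sections, and we perturb each
section independently. Consider two sections over a cube. If they move across
different walls, then these walls cross. Their charts at a vertex of the cube
lie near the ranges of the two wires, and these are disjoint compact sets by
Proposition \ref{wires}. Otherwise both sections are functions of one
coordinate. Their graphs are then two arcs in $[0,1]\times S$, which generically
do not meet. There are finitely many orbits of cubes. The speed bound holds
because the ranges consist of finitely many arcs.
\end{proof}

Let $\Sigma\subset E$ be the union of the crews. A lift of a section to
$X\times\til S$ restricts to a thread $\tau=(\tau_t)$ along any geodesic. If the
section is in the crew of $T$, we say that $\tau$ {\bf cuts} a static line
$\beta$ of $T$ when $\beta$ separates the endpoints of the corresponding lift of
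$\eta^0$. Every such $\tau$ cuts some static line, and every static line is cut
by some such $\tau$.

\begin{prop}\label{sweep}
Given $\Delta',\epsilon>0$, the following holds for $I$ large. Let $T$ be a
window in a bi-infinite geodesic, and let $\tau$ cut the static line $\beta$.
Then there are a point $y\in\beta$ and an edge $j\in[t^-,t^+]$ such that:
\begin{enumerate}
\item $\tau_{t^-}$ and $\tau_{t^+}$ lie on opposite sides of $\beta$;
\item $\iota_{t}(y,\tau_{t})\ge\Delta'$ for $t=t^-,t^+$;
\item for every spine edge $k\ge t^+$, we have
$m_j\le|h_k(y,\tau)|\le3m_j$ and $n_{t^+}\le\epsilon m_j$.
\end{enumerate}
\end{prop}

\begin{proof}
The parts of the lifted path that come from $\eta^\pm$ miss $\beta$, which gives
(1). Let $y$ be a point where the middle part meets $\beta$. Let the lift of
$e_l$ run from $z$ to $z'$, so that $z'=\tau_{t^+}$. Then $d_t(y,z)\le C$ for
all $t\in T$, and $d_{j_l}(y,z')\le C$.

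Let the last exit have type $(w,w')$ and label $\theta$. Let $\mathcal I$ be the
set of edges after $j_l$, of colour $w'$, on which $\sigma_w\ne\theta$. Let $j$
be its first element. The exit is active, so $j\le j_l+p$.

Let $A_t$ be the last wire if $\sigma_w(x_t)=\theta$, and its image under the
map $(\cdot)^*$ otherwise. For $t\ge j_l$, the arcs $\Phi_te_l$ and $A_t$ have
the same endpoints, and they coincide at $t=j_l$. The twist at an edge
$i\notin\mathcal I$ takes $A_i$ to $A_{i+1}$. If $i\in\mathcal I$, then
$A_i=A_{i+1}$ meets $S_{w'}$ in one arc across one of its two annuli. The twist
then adds $\pm2b_{w'}$ or $\pm2a_{w'}$ in homology, according to the annulus.
Hence there is a unit vector $\mathbf e\in\R^2$ such that, for each spine edge
$k\ge t^+$,
\[h_k(z,z')=\sum_{i\in\mathcal I,\ i<k}\pm2m_i\,\mathbf e+O(1).\]
By Lemma \ref{tits}(1), each term is at most a quarter of the previous one. So
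the sum has length between $\frac43m_j$ and $\frac83m_j$.

By Lemma \ref{height}(1), $|h_k(y,z)|$ and $|h_k(z',\tau)|$ are at most
$Cn_{t^+}$. Choose a spine edge $i\in(j,j+p]$ with $i\ov j$. Then $t^+-i\ge I$,
so Lemma \ref{tits} gives
\[1\le n_{t^+}\le C2^{-I/r}n_i\le C'2^{-I/r}m_j .\]
This proves (3).

Now take $k=t^+$. By (3) and Lemma \ref{height}(2), the number $\iota_i(y,z')$
is at least $2^{I/r}/C-1$ for one of the last two spine edges $i\le t^+$. It is
at most $C$ for the first spine edge after $j_l$. By Proposition \ref{flare},
its maximum over the spine edges in $(j_l,t^+]$, being large, is attained at an
end. So it is attained at $t^+$. This proves (2) for $t^+$. Reversing the
geodesic gives the other case.
\end{proof}

\section{Periodic curves in branched covers}\label{sec-periodic}

Here we show that flaring confines periodic curves uniformly in all branched
covers of $E$ (Lemma \ref{hull}). We deduce that such curves are crossed by
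lifts of the sections (Proposition \ref{cross}).

\subsection{Covers and hulls}
A {\bf cover} is a bundle $F$ over a finite cover of $G\backslash X$, with
closed connected fiber, together with a fiberwise branched covering $F\to E$
that is branched only over $\Sigma$.

Any finite cover of the fiber of $F$, branched only over points of $\Sigma$, is
the fiber of a cover $F'\to F$. Indeed, after a finite cover of the base the
spare section lifts to $F$. The complement in $F$ of the preimage of $\Sigma$
then has fundamental group $\pi\rtimes G'$. A finite index subgroup $\pi'<\pi$
is normalized by a finite index subgroup $G''<G'$. Take the covering space for
$\pi'\rtimes G''$ and fill in the punctures.

The universal cover $\til F$ fibers over $X$. Pulling back $d_x$ makes the fiber
$\til F_x$ a hyperbolic cone surface with cone angles at least $2\pi$. It is
therefore a CAT($-1$) plane in which geodesics extend. The components of the
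preimage of a closed convex subset of $\til S$ are locally convex, hence convex.

Over each edge, extend the velocities of the sections to a time-dependent vector
field on $S$ of norm at most $D_0$, using bump functions. Do this equivariantly.
The flow lifts to every cover, and gives {\bf transport} maps
$\psi:\til F_t\to\til F_{t'}$ along any geodesic. Transport follows every lift
of every section, and commutes with the fundamental group of the fiber. In
$\til S$, transport over one edge moves points by at most $D_0$.

\begin{defn}
Let $g\ne1$ lie in the base group of $F$ and translate a bi-infinite geodesic
$\ell$ of $X$. A {\bf periodic curve} of $F$ along $\ell$ is a nontrivial
element $\gamma$ of the fundamental group of the fiber, whose conjugacy class is
fixed by a nonzero power of $g$. Let $\gamma_t\subset\til F_t$ be its oriented
axis. The {\bf hull} $\CC_t$ is the closed convex hull, in $(\til S,d_t)$, of
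the projection of $\gamma_t$.
\end{defn}

The image of $\gamma$ in $\pi_1(S)$ may be trivial, in which case the hulls are
compact.

\begin{lemma}\label{hull}
There are $D,\Delta$, independent of $I$, $F$, $\ell$ and $\gamma$, such that:
\begin{enumerate}
\item each point of $\CC_t$ lies on a $D$-thread $y$ with $y_{t'}\in\CC_{t'}$
for all $t'$;
\item for each spine edge $j$, the $\iota_j$-diameter of $\CC_j$ is at most
$\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The line $\psi(\gamma_t)$ lies in a component of the preimage of the closed
$d_{t+1}$-convex hull of $\psi(\CC_t)$. This component is convex, so it contains
the geodesic $\gamma_{t+1}$ with the same ends. The set $\psi(\CC_t)$ is within
$D_0$ of $\CC_t$, and $\CC_t$ is uniformly quasiconvex for $d_{t+1}$. So
$\CC_{t+1}$ lies in a uniform neighbourhood of $\CC_t$. The same holds with $t$
and $t+1$ exchanged, which gives (1).

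Let $\bar\gamma\in\pi_1(S)$ be the image of $\gamma$. The numbers
$i(\bar\gamma,\alpha_j)$ are periodic in $j$. Applying Proposition \ref{flare}
at their maximum over the spine shows that they vanish on the spine. So for a
spine edge $j$, the element $\bar\gamma$ fixes a point of the tree dual to
$\alpha_j$. The projection of $\gamma_j$ is compact modulo $\bar\gamma$, so it
has finite $\iota_j$-diameter. Since $\iota_j$-balls are convex, $\CC_j$ has
finite $\iota_j$-diameter $\Delta_j$.

By periodicity the $\Delta_j$ take finitely many values. By (1) and Proposition
\ref{flare}, consecutive spine edges $i<j<k$ satisfy
$\Delta_i+\Delta_k\ge4\Delta_j-C$. Hence $\max\Delta_j\le C/2$.
\end{proof}

Lemmas \ref{hull} and \ref{height} give a constant $C_1$, independent of $I$,
with the following property. Let $o$ be a $D$-thread in the hulls, let $y$ be a
point within $1$ of $\CC_t$, and let $k\ge t$ be a spine edge. Then
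\begin{equation}\label{eq-band}
|h_k(o,y)|\le C_1n_t .
\end{equation}
To see this, take a $D$-thread $o'$ in the hulls with $d_t(o'_t,y)\le1$. Bound
$h_k(o,o')$ by Lemma \ref{height}(2), and $h_k(o',y)$ by Lemma \ref{height}(1).

\begin{assume}\label{standing}
From now on $I$ is fixed so that Proposition \ref{sweep} holds with
$\Delta'=2\Delta+4c_0+3$ and $\epsilon<\min\{1/16,1/(2C_1)\}$. This fixes the
windows, the sections and the transport maps.
\end{assume}

\subsection{Crossings}
Let $\gamma$ be a periodic curve of $F$ along $\ell$, and let $T$ be a window in
$\ell$.

\begin{defn}
A lift $\tau$ to $X\times\til S$ of a section in the crew of $T$ is
{\bf effective} if it cuts a static line, and the point $y$ of Proposition
\ref{sweep} is within $1$ of $\CC_t$ for both $t=t^\pm$.

A lift $\tau$ to $\til F$ {\bf crosses $\gamma$ in $T$} if it lies over an
effective lift, and the side of $\gamma_{t^-}$ containing $\tau_{t^-}$ is
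opposite to the side of $\gamma_{t^+}$ containing $\tau_{t^+}$.
\end{defn}

By Proposition \ref{sweep}(2) and Lemma \ref{hull}(2), an effective lift
satisfies
\begin{equation}\label{eq-clear}
\iota_t(\tau_t,z)>\Delta+3c_0\qquad\text{for }t=t^\pm\text{ and all }z\in\CC_t .
\end{equation}
In particular it is outside the hull at these two times.

\begin{lemma}\label{distinct}
Let $\tau,\tau'$ be lifts of the same section that are effective in disjoint
windows $T,T'$ of $\ell$. Then they differ by an element of $\pi_1(S)$ that is
nonzero in $H_1(S;\Z)$.
\end{lemma}

\begin{proof}
Suppose that $T$ comes first, and take a spine edge $k$ beyond $T'$. Let $j,j'$
be the edges given by Proposition \ref{sweep}, and let $o$ be a $D$-thread in
the hulls. Part (3) of that proposition and \eqref{eq-band} give
\[|h_k(o,\tau)|\ge m_j/2,\qquad
|h_k(o,\tau')|\le4m_{j'}\le8n_{t^+}\le8\epsilon m_j<m_j/2,\]
where $t^+$ belongs to $T$. So $h_k(\tau,\tau')\neq0$.
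\end{proof}

Fix $c_1\ge1$ such that, in every cover, transport over at most $R_0$ edges is
$c_1$-bi-Lipschitz, and takes each geodesic to within Hausdorff distance $c_1$
of the geodesic with the same ends. This is possible because the transport maps
are lifted from $E$ and all fibers are CAT($-1$).

An equivariant homotopy from $\psi(\gamma_{t^-})$ to $\gamma_{t^+}$ is a locally
finite mod $2$ chain $Z(\gamma)$ in $\til F_{t^+}$. Its multiplicity at a point
off the two lines is $1$ exactly when the point lies on different sides of them.
Such points are within $c_1$ of $\gamma_{t^+}$. Since
$\tau_{t^+}=\psi(\tau_{t^-})$, a lift $\tau$ lying over an effective lift
crosses $\gamma$ if and only if $Z(\gamma)$ has multiplicity $1$ at $\tau_{t^+}$.

\begin{prop}\label{cross}
There are $\rho,c_2$, independent of $F$, $\ell$, $\gamma$ and $T$, such that:
\begin{enumerate}
\item If the projections to $\til S$ of $z_1,z_2\in\gamma_{t^-}$ are at least
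$\rho$ apart, then some lift $\tau$ crosses $\gamma$ in $T$, with $\tau_{t^-}$
within $c_2$ of $[z_1,z_2]$.
\item If $\CC_{t^-}$ has diameter at least $\rho$, then no lift $\tau$ to
$X\times\til S$ of a section in the crew of $T$ has $\tau_t\in\CC_t$ for both
$t=t^\pm$.
\end{enumerate}
\end{prop}

\begin{proof}
There are finitely many types, so we fix $T$. Bars denote projections to
$\til S$.\smallskip

\noindent(1) Consider any sequence of configurations with
$d_{t^-}(\bar z_1,\bar z_2)\to\infty$. It suffices to prove the conclusion along
a subsequence, with $c_2$ depending only on $c_1$.

By Lemma \ref{hull}, $\iota_j(\bar z_1,\bar z_2)$ is bounded for the spine edges
$j$ of $T$. By Lemma \ref{windows} and Proposition \ref{flare}, it is then also
bounded for all $j\in[t^-,t^+]$. So $[\bar z_1,\bar z_2]$ contains longer and
longer subsegments that cross no geodesic lift of any of these $\alpha_j$.
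Translate their midpoints into a compact set by $\pi_1(S)$, and pass to a
subsequence. Then $[\bar z_1,\bar z_2]$ converges to a complete
$d_{t^-}$-geodesic $\beta$, whose ends link no lift of any of these $\alpha_j$.

We claim that $\beta$ is static. Suppose inductively that it is a
$d_j$-geodesic, with $j\in[t^-,t^+]$. If it met a lift of $Y_j$, it would lie in
that lift. By Lemmas \ref{fill} and \ref{windows}, it would then link a lift of
$\alpha_k$ for some spine edge $k$ of $T$. So it misses the lifts of $Y_j$, and
is also a $d_{j+1}$-geodesic. Every colour of $T$ occurs in $[t^-,t^+]$, which
proves the claim.

Let $\bar\tau$ cut $\beta$. Choose $z_i'\in\gamma_{t^+}$ within $c_1$ of
$\psi z_i$. The $d_{t^+}$-geodesics $[\bar z_1',\bar z_2']$ also converge to
$\beta$, so $\bar\tau$ is eventually effective. Consider the loop
\[\lambda=\psi[z_1,z_2]\cdot[\psi z_2,z_2']\cdot[z_2',z_1']\cdot[z_1',\psi z_1]\]
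in $\til F_{t^+}$. The simply connected sets $\psi(\CC_{t^-})$ and $\CC_{t^+}$
miss $\bar\tau_{t^+}$. So in computing the winding number of $\bar\lambda$ about
$\bar\tau_{t^+}$, we may replace its two long sides by
$\psi[\bar z_1,\bar z_2]$ and $[\bar z_2',\bar z_1']$. These converge to
$\psi\beta$ and $\beta$, while the short sides tend to the ends of $\beta$. By
Proposition \ref{sweep}(1), the winding number is eventually odd.

Hence $\lambda$ has odd winding number about $\tau_{t^+}$, for some lift $\tau$
of $\bar\tau$. This point is within $2c_1$ of $[z_1',z_2']$, because that
neighbourhood is convex and contains $\lambda$. Its distance from each $z_i'$
tends to infinity. The chain $Z(\gamma)$ differs from a filling of $\lambda$ by
chains supported within a bounded distance of
$\gamma_{t^+}\setminus[z_1',z_2']$. So $Z(\gamma)$ eventually has multiplicity
$1$ at $\tau_{t^+}$. Transporting back to $t^-$ gives the bound $c_2$.\smallskip

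\noindent(2) Up to $\pi_1(S)$ there are finitely many $\tau$. Fix one, together
with $\beta$ and $y$ as in Proposition \ref{sweep}. Let $U^\pm$ be the
half-plane beyond the first lift of $\alpha_{t^\pm}$ met on the way from $y$ to
$\tau_{t^\pm}$. These half-planes lie on opposite sides of $\beta$, and are not
asymptotic to it. So their ideal boundaries are disjoint.

Suppose that $\tau_{t^\pm}\in\CC_{t^\pm}$ for both signs. Since
$\Delta'\ge\Delta+3$, we have $\CC_{t^\pm}\subset U^\pm$. By Lemma
\ref{hull}(1), $\CC_{t^-}$ then lies in the intersection of $U^-$ with a fixed
neighbourhood of $U^+$. This intersection is bounded, and we take $\rho$ larger
than its diameter.
\end{proof}

\begin{defn}
A cover $F$ is {\bf shallow} if there is $\Lambda$ such that, for every vertex
$x$, each component of the preimage in $\til F_x$ of a closed $\rho$-ball of
$(\til S,d_x)$ has diameter less than $\Lambda$.
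\end{defn}

The bundle $E$ is shallow. In a shallow cover, every segment of $\gamma_{t^-}$
of length $\Lambda$ contains points $z_1,z_2$ as in Proposition \ref{cross}(1).
In particular Proposition \ref{cross}(2) always applies.

\section{Convex cocompactness}\label{sec-tower}

In this section we remove all periodic curves and prove Theorem \ref{main}.

Each $g\neq1$ in $G$ has a power that translates a geodesic $\ell$ of $X$
\cite{Hag}. Cut a ray of $\ell$ into consecutive intervals of length $R_0$, and
choose a window in each. Some type $\kappa$ occurs in a set of intervals of
upper density at least $1/\kappa_0$. Fix these choices, and say that $g$
{\bf has type $\kappa$}. We say that $g$ is pseudo-Anosov on a cover $F$ if a
power of $g$ lying in the base group of $F$ has pseudo-Anosov monodromy.

\begin{prop}\label{round}
Let $F$ be a shallow cover that is unbranched over the crew of type $\kappa$.
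There is a shallow cover $F'\to F$, branched only over that crew, such that:
\begin{enumerate}
\item every element that is pseudo-Anosov on $F$ is pseudo-Anosov on $F'$;
\item every element of type $\kappa$ is pseudo-Anosov on $F'$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Start with $E$, and apply Proposition \ref{round} for $\kappa=1,\dots,\kappa_0$.
We get a cover with fiber $S'$ and base group $G'$, on which every nontrivial
element is pseudo-Anosov. In particular $G'\to MCG(S')$ is injective.

The map $H_1(S';\R)\to H_1(S;\R)$ is surjective and equivariant. By Corollary
\ref{undistorted}, the norm of $g\in G'$ on $H_1(S';\R)$ is at least exponential
in $d(\ast,g\ast)$. It is at most exponential in the word length of $g$ in
$MCG(S')$. So $G'$ is undistorted. By the theorem of Bestvina, Bromberg, Kent
and Leininger \cite{BBKL} recalled in the Introduction, $G'$ is convex
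cocompact. The extension is hyperbolic by \cite{Ham}.
\end{proof}

\begin{scheme}
The proof of Proposition \ref{round} has three steps.
\begin{enumerate}
\item[Step 1:] We describe a tower of double covers with sparse branch loci. Its
geometry is bounded independently of how these loci are selected.
\item[Step 2:] We select each branch locus so that it meets every large set of
lifts that could be a set of crossings.
\item[Step 3:] We show that a periodic curve would give such a set at some
stage of the tower.
\end{enumerate}
\end{scheme}

\subsection{Step 1: The tower}
Let $\Lambda$ be the constant of $F$, and choose $L>\Lambda$ large compared with
$c_1$. By residual finiteness of surface groups, there is an unbranched cover
$F^0\to F$ in which every nontrivial element of the fiber group moves every
point of every $\til F^0_x$ by more than $2L$. After a finite cover of the base,
the preimage of the crew in $F^0$ is a disjoint union of sections
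$s_1,\dots,s_M$.

We define $F^M\to\dots\to F^0$ inductively. Let $\widehat F^{i}$ be the covering
space of $F^i$ corresponding to the kernel of $\pi_1F^i\to\pi_1F^0$. At stage
$i$, let $\Xi<\pi_1F^0$ be the deck group of $\widehat F^{i-1}\to F^{i-1}$, and
let $\Pi\lhd\Xi$ be the subgroup acting trivially on $X$.

\begin{defn}
A {\bf selection} at stage $i$ chooses, for each lift of $s_i$ to $\til F^0$,
exactly one of its lifts to $\widehat F^{i-1}$. It is required to be invariant
under a finite index subgroup $\Pi'<\Pi$.
\end{defn}

Take the quotient of a fiber of $\widehat F^{i-1}$ by a subgroup of index two in
$\Pi'$. This is a closed surface with an even number of selected points. Let
$F^i$ be a cover whose fiber is a double cover branched exactly at these points.
Then $\widehat F^i\to\til F^0$ has degree at most $2^i$. The branch values of
$\til F^i\to\til F^{i-1}$ are the lifts of $s_i$ lying over selected lifts; we
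call these selected too. All their preimages have local degree two.

We put $F'=F^M$. A constant is {\bf uniform} if it depends only on $F^0$, $L$
and $M$, and not on the selections.

\begin{lemma}\label{balls}
Each component of the preimage in $\til F^i_x$ of a closed $L$-ball of
$\til F^0_x$ has degree at most $2^i$ and diameter at most $2^{i+1}L$. The
branch values of $\til F^i_x\to\til F^{i-1}_x$ are more than $L$ apart. Each
$F^i$ is shallow.
\end{lemma}

\begin{proof}
We induct on $i$. A component at level $i-1$ is compact and convex. Its
stabilizer in the torsion-free fiber group is trivial, so it embeds in
$\widehat F^{i-1}$. The ball contains at most one lift of $s_i$. So the
component contains at most one branch value, and passing to level $i$ at most
doubles its degree and diameter. This proves the first two claims. The last
follows from $L>\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{round}(1)]
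Suppose that $g$ is pseudo-Anosov on $F^0$ and on $F^{i-1}$, but not on $F^i$.
Puncture the intermediate closed surface at the selected points. Pseudo-Anosov
maps lift to the branched double cover, so a power of $g$ is reducible on the
punctured surface. A reducing curve must bound a disc containing at least two
punctures. Lifting this disc, we find $\til g\in\pi_1F^{i-1}$, lying over a
nonzero power of $g$, that preserves two selected lifts $\tau\ne\tau'$ in
$\til F^{i-1}$.

If their images in $\til F^0$ are distinct, these images differ by a nontrivial
element of the fiber group of $F^0$, which commutes with the image of $\til g$.
Otherwise $\tau,\tau'$ have the same image in $\widehat F^{i-1}$. They then
differ by a nontrivial element of the fiber group of $F^{i-1}$, which commutes
with $\til g$. In both cases a power of a pseudo-Anosov map of a closed surface
fixes a nontrivial conjugacy class, which is impossible.
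\end{proof}

For the next two lemmas, let $\gamma$ be a periodic curve of $F^M$ along a
geodesic that contains a window $T$ of type $\kappa$. Let $\gamma^i$ be its
image in the fiber group of $F^i$.

\begin{lemma}\label{straight}
Each $\gamma^i$ is nontrivial. For $t=t^\pm$ and $i'<i$, the projection of
$\gamma^i_t$ to $\til F^{i'}_t$ is a uniform quasigeodesic.
\end{lemma}

\begin{proof}
By downward induction and the Morse lemma, it suffices to treat the projection
$\pi$ from level $i$ to level $i-1$, assuming $\gamma^i\ne1$. The path
$\pi\gamma^i_t$ is piecewise geodesic. Its corners are branch values, so its
pieces have length at least $L$.

Let $\tau_t\in\gamma^i_t$ be a ramification point, on a lift $\tau$ of $s_i$. By
Proposition \ref{cross}(2), there is $t'\in\{t^-,t^+\}$ with
$\tau_{t'}\notin\gamma^i_{t'}$. The $L$-ball about $\tau_{t'}$ contains no other
ramification point. So the part of $\gamma^i_{t'}$ in this ball projects to a
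geodesic.

Let $z_1,z_2$ be the points of $\gamma^i_t$ at distance $L/(4c_1)$ from
$\tau_t$. Their transports to time $t'$ are within $c_1$ of points $z_1',z_2'$
of that part, and $\tau_{t'}$ is within $2c_1$ of $[z_1',z_2']$. Hence
$\pi\tau_{t'}$ is within $3c_1$ of $[\psi\pi z_1,\psi\pi z_2]$. Transporting
back, $\pi\tau_t$ is within $4c_1^2$ of $[\pi z_1,\pi z_2]$.

Thus the Gromov product of $\pi z_1,\pi z_2$ at the corner is at most $4c_1^2$.
As $L$ is large compared with $c_1$, the local-to-global principle in CAT($-1$)
spaces shows that $\pi\gamma^i_t$ is a uniform quasigeodesic. In particular
$\gamma^{i-1}\ne1$.
\end{proof}

The projection of $\gamma^i_t$ to a lower level lies in one component of the
preimage of its hull. This component is convex, so it contains the axis at that
level. It follows that the hulls increase with $i$. So a lift that is effective
for $\gamma^{i-1}$ is also effective for $\gamma^i$.

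\begin{lemma}\label{parity}
Suppose that a lift $\tau$ to $\til F^{i-1}$ crosses $\gamma^{i-1}$ in $T$. Then
$\tau$ is not selected at stage $i$, and some lift of $\tau$ to $\til F^i$
crosses $\gamma^i$ in $T$.
\end{lemma}

\begin{proof}
The chain $\pi_*Z(\gamma^i)$ is locally finite, since $\gamma^{i-1}\ne1$. Let
$\CC_t$ be the hulls of $\gamma^i$. The lines $\pi\gamma^i_t$ and
$\gamma^{i-1}_t$ are equivariantly homotopic over $\CC_t$. So $\pi_*Z(\gamma^i)$
and $Z(\gamma^{i-1})$ have the same multiplicities outside the preimage of
$\psi(\CC_{t^-})\cup\CC_{t^+}$. By \eqref{eq-clear} this applies at
$\tau_{t^+}$. Therefore
\[1\equiv\sum_{\pi(z)=\tau_{t^+}}\deg_z(\pi)\,
\operatorname{mult}_zZ(\gamma^i)\pmod2 .\]
So some preimage of $\tau_{t^+}$ has odd local degree and odd multiplicity.
\end{proof}

\subsection{Step 2: Choice of the branch locus}
Fix a stage $i$, and suppose that $F^{i-1}$ has been built. Choose, once for all
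stages, a $\pi_1F^0$-invariant family of locally finite $1$-nets in the fibers
$\til F^0_x$. Their preimages are $1$-nets in $\til F^{i-1}_x$. By Lemma
\ref{balls}, the number of net points in a ball of given radius is uniformly
bounded. Transport identifies the circles at infinity of the fibers.

\begin{defn}
A {\bf record} of length $R$ consists of a geodesic $x_0,\dots,x_R$ in $X$, and
net points $o_t\in\til F^{i-1}_t$ with $d(\psi o_t,o_{t+1})\le2c_1+1$. Given
$P\ge1$, its {\bf candidates} are the lifts $\tau$ of $s_i$ to $\til F^{i-1}$
with $d(\tau_t,o_t)\le P$ for some $t$.
\end{defn}

For $t<R$, let $\mathcal D_t$ be the component containing $o_t$ of the preimage
of the closure of
\[\{z\in\til S:\iota_t(z,\bar o_t)\le\Delta+c_0\}.\]
It is closed and convex. Suppose that $\tau$ is a candidate with
$\tau_t\notin\mathcal D_t$. Extend the shortest segment from $\mathcal D_t$ to
$\tau_t$ to a geodesic ray, and let $\xi(\tau,t)$ be its end. Make these choices
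equivariantly. Then $\tau_t$ and $\xi(\tau,t)$ lie on the same side of every
complete geodesic in $\mathcal D_t$.

\begin{defn}
Given a record and two points on the circle at infinity, the associated
{\bf pattern} is the set of candidates $\tau$ for which the two points separate
some $\xi(\tau,t)$ from some $\xi(\tau,t')$.
\end{defn}

We now choose $\Pi'$. In the rest of this subsection, $c$ denotes uniform
constants that do not depend on $P$ or $R$. Constants $C_P$ may depend on $P$
and on $F^{i-1}$, but not on $R$.

Let $\Pi_P<\Pi$ be a characteristic subgroup of finite index whose nontrivial
elements move every point of every $\til F^0_x$ by more than $2P$. At time $0$,
any two candidates of a record are within $C_Pe^{cR}$ of each other. So there is
a positive integer $q\le C_Pe^{cR}$ with the following property: if the
projections of two candidates to $X\times\til S$ differ by an element that is
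nonzero in $H_1(S;\Z)$, then that element is nonzero in $H_1(S;\Z/q)$. Put
\[\Pi'=\Pi_P\cap\ker\big(\Pi\to H_1(S;\Z/q)\big).\]
This subgroup is normal in $\Xi$. The {\bf size} of a pattern is the number of
$\Pi'$-orbits represented by the projections of its members to $\til F^0$.

\begin{lemma}\label{random}
There is a uniform constant $A$, independent of $P$, such that for all large $R$
some $\Pi'$-invariant selection meets every pattern of size at least $AR$.
\end{lemma}

\begin{proof}
Up to $\pi_1F^{i-1}$, there are at most $C_Pe^{cR}$ records. Each has at most
$C_PR$ candidates, and so at most $C_PR^2$ points $\xi(\tau,t)$. A pattern
depends only on the position of two points among these. So there are at most
$C_PR^4e^{cR}$ orbits of patterns.

Let $\mathcal Y$ be the set of $\Pi'$-orbits of lifts of $s_i$ to
$\widehat F^{i-1}$. Whether a $\Pi'$-invariant selection meets a pattern depends
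only on the image of the pattern in $\mathcal Y$. The set $\mathcal Y$ embeds
$\Xi$-equivariantly in a product of two sets. The first is the set of
$\Pi_P$-orbits of lifts. The second is the set of lifts to $X\times\til S$ of
the underlying section of $E$, modulo the kernel of $\pi_1(S)\to H_1(S;\Z/q)$.
The second set is a torsor for $H_1(S;\Z/q)$, on which $\Xi$ acts affinely. So
$\Xi$ acts on $\mathcal Y$ through a group of order at most $C_Pq^{b^2+b}$,
where $b$ is the rank of $H_1(S)$. Thus, after enlarging $c$ and $C_P$, all the
patterns together have at most $C_PR^4e^{cR}$ images in $\mathcal Y$.

Over each $\Pi'$-orbit of lifts of $s_i$ to $\til F^0$ lie at most $2^M$
elements of $\mathcal Y$. Choose one of them uniformly at random, independently
for each orbit. This defines a selection. It misses a given pattern of size at
least $AR$ with probability at most $\exp(-2^{-M}AR)$. Take $A=2^M(c+1)$. The
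probability of missing some such pattern is then at most $C_PR^4e^{-R}$, which
is less than $1$ for large $R$.
\end{proof}

\subsection{Step 3: No periodic curves}
Fix an integer $n\ge2\kappa_0M^2R_0A$. Below we determine a uniform radius $P$
from $n$. At each stage $i$ we apply Lemma \ref{random} with this same $P$, and
with a sufficiently large multiple $R_i$ of $R_0$. This completes the
construction of the tower.

\begin{proof}[Proof of Proposition \ref{round}(2)]
Let $g$ have type $\kappa$, and suppose that it is not pseudo-Anosov on $F^M$.
Then $F^M$ has a periodic curve $\gamma$ along $\ell$. Choose points
$o^M_t\in\gamma^M_t$ with $d(\psi o^M_t,o^M_{t+1})\le c_1$ along the chosen ray.
Let $o^i_t$ be their projections to level $i$.

Let $T$ be one of the chosen windows of type $\kappa$. By Lemma \ref{straight},
$o^i_t$ is uniformly close to $\gamma^i_t$ for $t=t^\pm$. Starting near
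$o^0_{t^-}$, take $n$ segments of $\gamma^0_{t^-}$ of length $\Lambda$,
separated by gaps of length $2c_2+1$. Proposition \ref{cross}(1) gives $n$
distinct lifts that cross $\gamma^0$ in $T$. For some index $i=i(T)$, at least
$n/M$ of them are lifts of $s_i$.

By Lemma \ref{parity}, each of these has a lift to level $i-1$ that crosses
$\gamma^{i-1}$. At time $t^+$, such a lift is within $c_1$ of
$\gamma^{i-1}_{t^+}$, and its projection to level $0$ is within a uniform
multiple of $n$ from $o^0_{t^+}$. By Lemma \ref{straight}, it is therefore
within a uniform multiple of $n$ from $o^{i-1}_{t^+}$. We define $P-1$ to be
this last bound. It does not depend on $g$, $\gamma$, $T$ or the selections.

For some $i$, the intervals whose window $T$ has type $\kappa$ and $i(T)=i$ have
upper density at least $1/(\kappa_0M)$. So some run of consecutive intervals, of
total length $R_i$, contains at least $R_i/(2\kappa_0MR_0)$ of them. Over this
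run choose net points $o_t$ within $1$ of $o^{i-1}_t$. They form a record.
Consider its pattern for the two ends of $\gamma^{i-1}$.

At a spine edge $t$, the set $\mathcal D_t$ contains the component through
$o^{i-1}_t$ of the preimage of the hull of $\gamma^M$. It therefore contains
$\gamma^{i-1}_t$. The crossing lifts found above are candidates. By
\eqref{eq-clear} for $\gamma^M$, they lie outside $\mathcal D_t$ at the times
$t^\pm$ of their windows. Hence they all belong to the pattern.

Their projections to $\til F^0$ lie in distinct $\Pi'$-orbits. For lifts from
the same window, this follows from the choice of $\Pi_P$. For lifts from
different windows, it follows from Lemma \ref{distinct} and the choice of $q$.
So the size of the pattern is at least
\[\frac nM\cdot\frac{R_i}{2\kappa_0MR_0}\ \ge\ AR_i .\]
Thus some member $\tau$ of the pattern is selected at stage $i$.

It remains to see that \emph{no} member of this pattern can be selected. Here
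the definition of the pattern must be read with the times $t,t'$ restricted to
spine edges, so we include the set of spine edges as part of a record. This
multiplies the number of records by at most $2^{R}$. It changes only the uniform
constant $c$ in Lemma \ref{random}, and we take $A$ accordingly. The lifts
counted above still belong to the pattern, since the times $t^\pm$ are spine
edges.

So there are spine edges $t<t'$ at which $\tau$ lies outside $\mathcal D_t$ and
$\mathcal D_{t'}$, and on opposite sides of $\gamma^{i-1}$. At both times the
set $\mathcal D$ contains $\gamma^{i-1}$ and the projection of $\gamma^i$. The
computation in Lemma \ref{parity} therefore applies, with $t,t'$ in place of
$t^-,t^+$ and with these convex sets in place of the preimages of the hulls. It
shows that $\tau$ has a preimage of odd local degree. So $\tau$ is not selected,
a contradiction.
\end{proof}

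\section{Consequences and examples}\label{sec-ex}

We conclude by applying Theorem \ref{main} to some known cubulated groups.

\subsection{Hyperbolic manifolds}

\begin{proof}[Proof of Corollary \ref{cor-mfd}]
In both cases $\pi_1(M)$ is cubulated, by Bergeron and Wise \cite{BW}. In
dimension three this rests on the work of Kahn and Markovi\'c \cite{KM}. Now
apply Theorem \ref{main}. Closed arithmetic hyperbolic manifolds of simplest
type exist in every dimension $n$, and their fundamental groups have
cohomological dimension $n$.
\end{proof}

The associated surface bundles give, for every $n\ge3$, a closed aspherical
$(n+2)$-manifold with hyperbolic fundamental group that fibers over a closed
hyperbolic $n$-manifold.

\subsection{Purely pseudo-Anosov groups}
Being purely pseudo-Anosov passes to subgroups. So every subgroup of a cubulated
hyperbolic group is virtually isomorphic to a purely pseudo-Anosov group. Brady
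\cite{Bra} constructed a cubulated hyperbolic group with a finitely presented
subgroup that is not of type $FP_3$. Both properties of this subgroup pass to
its finite index subgroups. Hence:

\begin{cor}
The mapping class group of some closed surface has a finitely presented purely
pseudo-Anosov subgroup that is not of type $FP_3$, and so is not hyperbolic.
\end{cor}

\begin{rmk}
The proof gives no useful bound on the genus of $S'$ or on the index of $G'$. It
does not decide whether one can take $G'=G$. It also does not treat the question
of Kent and Leininger for cusped manifolds, or for closed manifolds that are not
known to be cubulated.
\end{rmk}

\end{document}
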